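\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\close}{\texttt{close}}
\newcommand{\far}{\texttt{far}}
\newcommand{\Scan}{\textsc{Scan}}
\newcommand{\Search}{\textsc{Search}}
\newcommand{\Test}{\textsc{Test}}
\newcommand{\Cover}{\textsc{Cover}}

\title{Almost Optimal Sublinear Algorithms for Gap Edit Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the $t$ vs $T$ gap problem we have query access to two strings of length $n$,
and must decide whether their edit distance is at most $t$ or more than $T$.
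Goldenberg, Krauthgamer and Saha [FOCS 2019] solved the case $T=\Theta(t^2)$ in
time $\tilde O(n/t+t^3)$. Up to subpolynomial factors, the best bounds for this
case are now $n/t^{3/2}$ [Goldenberg, Kociumaka, Krauthgamer and Saha, FOCS 2022]
and $n/t^2+\sqrt{nt}+t^2$ [Bringmann, Cassis, Fischer and Kociumaka, SODA 2024].

We determine the complexity of the problem, up to subpolynomial factors, as soon
as $T/t$ exceeds a certain function $n^{o(1)}$. Our algorithm runs in time
$(n/T+\sqrt{nt/T})\cdot n^{o(1)}$, and every algorithm needs
$\Omega(n/T+\sqrt{nt/T})$ queries. The quadratic gap thus has complexity
$n/t^2+\sqrt{n/t}$. A subpolynomial gap has complexity $n/t+\sqrt n$, which
answers a question of Bringmann et al.

The algorithm uses the fact that the shifts under which two strings nearly match
are approximately closed under alternating sums. This lets it choose a shift
whose failure rules out many other shifts as well.
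\end{abstract}

\section{Introduction}

The \emph{edit distance} $\ed(x,y)$ is the least number of insertions, deletions
and substitutions that turn the string $x$ into the string $y$~\cite{Lev65}. For
strings of length $n$ at distance $t$, it can be computed in time
$O(n+t^2)$~\cite{LMS98}, and a truly subquadratic algorithm for all inputs would
refute the strong exponential time hypothesis~\cite{BI15}. Approximation is much
cheaper. Time $n^{1+\epsilon}$ suffices for a polylogarithmic factor~\cite{AKO10}
and even a constant factor~\cite{AN20}, and a recent preprint announces an
approximation scheme in almost linear time~\cite{OAI26}.

\paragraph{Sublinear time}
An algorithm that reads only part of its input cannot notice a single edit. One
therefore studies the \emph{$t$ vs $T$ gap problem}, where the answer must be
\close{} if $\ed(x,y)\le t$ and \far{} if $\ed(x,y)>T$. Goldenberg, Krauthgamer
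and Saha~\cite{GKS19} solved the quadratic gap problem, $T=\Theta(t^2)$, in time
$\tilde O(n/t+t^3)$, and several later papers reduced both the time and the
gap.\footnote{The notation $\tilde O(\cdot)$ hides factors polylogarithmic in
$n$, and $\hat O(\cdot)$ hides factors $n^{o(1)}$.}

\paragraph{What is the right running time?}
An algorithm faces two separate costs.
\begin{itemize}
\item It has to detect $T$ scattered substitutions. This takes $\Omega(n/T)$
queries, as for Hamming distance.
\item It has to find out how far $y$ is shifted against $x$. This takes
$\Omega(\sqrt t)$ queries when $T=\Theta(n)$~\cite{BEK03}, and $\Omega(\sqrt n)$
queries when $T=\Theta(t)$~\cite{AN10}.
\end{itemize}
Known algorithms were almost optimal only for small $t$, where the first cost
dominates, or for $T$ close to $n$. We show that the second cost is
$\sqrt{nt/T}$, and that paying these two costs suffices.

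\subsection{Results}

Let $\Psi=2^{(\log n)^{3/4}(\log\log n)^{1/4}}$, so that $\Psi=n^{o(1)}$.

\begin{theorem}\label{thm:main}
There are a constant $c_0$ and a randomized algorithm with the following
guarantees. On strings $x,y$ of length $n$ and integers $t\ge1$ and
$T\in[t\Psi^{c_0},n]$, its query and time complexity is
\[
  \Big(\frac nT+\sqrt{\frac{nt}{T}}\Big)\cdot\Psi^{O(1)} .
\]
\begin{itemize}
\item If $\ed(x,y)\le t$, it outputs \close{} with probability at least $2/3$.
\item If $\ed(x,y)>T$, it outputs \far{} with probability at least $2/3$.
\end{itemize}
\end{theorem}

The algorithm works on a word RAM, for any alphabet whose symbols fit in a word.
Its bound cannot be improved by more than the factor $\Psi^{O(1)}$.

\begin{theorem}\label{thm:lower}
For integers $1\le t\le T\le n/80$, every randomized algorithm for the $t$ vs $T$
gap problem on binary strings, adaptive or not, makes
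$\Omega(n/T+\sqrt{nt/T})$ queries.
\end{theorem}

\begin{corollary}\label{cor:quad}
For every $t\le\sqrt n$, the $t$ vs $t^2$ gap problem can be solved in time
$\hat O(n/t^2+\sqrt{n/t})$. For $t\le\sqrt{n/80}$ this is optimal up to a factor
$n^{o(1)}$.
\end{corollary}

Indeed, Theorem~\ref{thm:main} applies if $t\ge\Psi^{c_0}$, and for smaller $t$
the exact algorithm of~\cite{LMS98} meets the bound. We obtain two further
results along the way. The distance can be estimated within a factor $n^{o(1)}$
in time $\hat O(n/(1+\ed(x,y))+\sqrt n)$ (Corollary~\ref{cor:estimate}). With
non-adaptive queries, the gap problem can be solved in time
$\hat O(n\sqrt t/T)$ (Corollary~\ref{cor:nonadaptive}).

Unlike the algorithm of~\cite{GKS19}, ours has two-sided error and does not output
an alignment. Because of the factor $\Psi^{O(1)}$, we claim no improvement for
$t\le\Psi^{O(1)}$. Constant gaps remain open.

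\paragraph{Previous Work}
The table lists running times for the two most studied gaps, ignoring factors
$n^{o(1)}$. A dash means that the paper gives no truly sublinear time bound.
\begin{center}
\begin{tabular}{lll}
\hline
Reference & $T=\Theta(t^2)$ & $T=t\cdot n^{o(1)}$\\ \hline
Andoni and Onak~\cite{AO12} & $n^2/t^3$ & --\\
Goldenberg, Krauthgamer and Saha~\cite{GKS19} & $n/t+t^3$ & --\\
Kociumaka and Saha~\cite{KS20} & $n/t+t^2$ & --\\
Brakensiek, Charikar and Rubinstein~\cite{BCR20} & $n/\sqrt t$ & --\\
Goldenberg et al.~\cite{GKKS22} & $n/t^{3/2}$ & --\\
Bringmann et al.~\cite{BCFN22} & $n/t^2+n^{0.8}+t^4$ & $n/t+t^4$\\
Bringmann et al.~\cite{BCFK24} & $n/t^2+\sqrt{nt}+t^2$ & $n/t+t^2$\\
This paper (tight) & $n/t^2+\sqrt{n/t}$ & $n/t+\sqrt n$\\ \hline
\end{tabular}
\end{center}
Write $t=n^\alpha$. For the quadratic gap we improve on all earlier bounds by a
polynomial factor whenever $1/5<\alpha<1/2$. At $t=n^{1/3}$, for instance, the
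time drops from $n^{1/2}$ to $n^{1/3}$. For a subpolynomial gap the improvement
holds whenever $1/3<\alpha<1$, and no truly sublinear time bound was known for
$\alpha\ge1/2$. Bringmann, Cassis, Fischer and Kociumaka~\cite{BCFK24} asked
whether the $t$ vs $t^{1+o(1)}$ problem can be solved in time
$\hat O(n/t+\sqrt n)$. Their algorithm does so for $t\le n^{1/3}$, and
Theorem~\ref{thm:main} covers all larger $t$. Adaptivity is necessary, since
non-adaptive algorithms need $\Omega(n\sqrt t/T)$ queries~\cite{GKKS22}.

Bounds of our form were known for two more restricted problems. Andoni and
Nguyen~\cite{AN10} approximate the edit distance of non-repetitive strings in time
$\tilde O(n/t+\sqrt n)$. Jin and Kociumaka~\cite{JK25} give near-optimal testers,
with matching lower bounds, that distinguish an exact occurrence of a pattern from
large Hamming distance at every shift. There one shift has to fit the whole
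pattern, whereas for edit distance the shift may change $t$ times.

\subsection{Techniques}

We follow Andoni, Krauthgamer and Onak~\cite{AKO10} in splitting $x$ recursively
into blocks and giving each block a random accuracy. Only about $n/T$ blocks are
then examined. The difficulty is to find, for each of them, a shift under which it
nearly matches $y$.

Our first tool is a non-adaptive procedure, \Scan{}, that classifies all shifts of
an interval at once. With tolerance $\tau$ it takes about $1/\sqrt\tau$ time per
symbol and per shift. It combines birthday sampling, as in~\cite{BEK03,AN10}, with
the idea of~\cite{AO12} of describing the distances among many substrings by one
sparse graph. Scanning the whole input would cost $n/\sqrt t$. Instead we fix
$\kappa\approx\max\{1,tT/n\}$, always scan with tolerance at least about $\kappa$,
and keep the total scanned length down to about $t+\kappa n/T$. Dividing by
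$\sqrt\kappa$ gives the bound of Theorem~\ref{thm:main}.

To scan so little, we can afford to test only a few shifts of each block
recursively. If $s_1,s_2,s_3$ are good shifts, then $s_1-s_2+s_3$ is nearly as
good, by the triangle inequality. This is a robust form of the observation, used
in~\cite{GKS19} and due to~\cite{CGK16}, that two matching shifts force a period.
We test a \emph{central} candidate, one that is a short alternating sum of
candidates even after any small fraction of them is deleted. If it fails, the
reason for its failure must rule out an $\Omega(1/\log n)$ fraction of all
candidates. The adaptive tester of~\cite{JK25} also shrinks a set of candidate
shifts with the help of a non-adaptive tester.

The main task is to record this reason in a form that can be checked against all
candidates cheaply. One short interval is not enough. A shift may fail through
many small errors, or because distant parts of the block need different
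corrections. A failed test therefore returns a \emph{certificate}, which is a
small random tree of sub-blocks. We cut this tree off where the sub-blocks become
about as long as the range of candidates, and apply \Scan{} to its $n^{o(1)}$
leaves. The shifts that a certificate accepts are again approximately closed under
alternating sums, so the argument can be repeated one level higher.

\paragraph{Organization}
Section~\ref{sec:prelim} introduces shifted distances and the non-adaptive tools.
Section~\ref{sec:main} develops central shifts and certificates, and then presents
and analyzes the algorithm. Section~\ref{sec:lower} proves the lower bound. The
appendices contain the deferred proofs.

\section{Preliminaries: Shifted Distances and Non-Adaptive Sampling}
\label{sec:prelim}

\paragraph{Notation}
Logarithms are to base $2$, and $n$ is sufficiently large. Intervals and shifts
are integral, while budgets and tolerances need not be. We write $\dist(s,F)$ for
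the distance from $s$ to a set $F\subseteq\mathbb Z$, with
$\dist(s,\emptyset)=\infty$. For a large constant $C$, put
\[
  L=\lceil C\log n\rceil,\qquad D=\lceil(\log n/\log\log n)^{1/4}\rceil .
\]
Let $B$ be the least power of $4$ with $B^D\ge n$, and let $N=B^D$. Then
$B=\Psi^{\Theta(1)}$, $N\le Bn$, and $L^{aD^2}\le B$ for every fixed $a$. We
append $N-n$ zeros to both strings, which preserves their distance, and then
extend them periodically, so that they are indexed by $\mathbb Z$.

\subsection{Edit Distance under a Shift}

For an interval $I$, let $x_I$ be the corresponding substring of $x$, and define
\[
  d_I(s)=\ed(x_I,y_{I+s}).
\]
This function has period $N$, and $d_{[0..N)}(0)$ is the distance between the
inputs. The next lemma holds for any two strings in place of $x,y$. The proofs of
Lemmas~\ref{lem:basic} and~\ref{lem:precision} are in Appendix~\ref{app:missing}.

\begin{lemma}\label{lem:basic}
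\begin{enumerate}
\item[(a)] $|d_I(s)-d_I(s')|\le2|s-s'|$.
\item[(b)] If $I'\subseteq I$, then $d_{I'}(s)\le d_I(s)$.
\item[(c)] If $I_1,\dots,I_m$ partition $I$, then $d_I(s)\le\sum_i d_{I_i}(s)$.
\item[(d)] Let $I_1,\dots,I_m\subseteq I$ cover each point at most $\mu$ times.
Then there are shifts $s_i$ with $|s_i-s|\le d_I(s)$ and
$\sum_i d_{I_i}(s_i)\le2\mu\, d_I(s)$.
\item[(e)] Let $m$ be odd, and suppose that $I^+$ contains
$I+(s_1-s_2)+\dots+(s_{2i-1}-s_{2i})$ for all $0\le i<m/2$. Then
$d_I(s_1-s_2+\dots+s_m)\le\sum_i d_{I^+}(s_i)$.
\end{enumerate}
\end{lemma}

We call $s_1-s_2+\dots+s_m$, for odd $m$, an \emph{alternating sum} of $m$ terms.

\subsection{Precision Sampling}

We use a simple form of precision sampling~\cite{IW05,AKO10}. For a power $m$ of
$4$, an \emph{$m$-precision} is a random $u\in\{1,1/4,\dots,1/m\}$ with
$\Pr[u\le4^{-e}]=4^{-e}$ for $0\le e\le\log_4m$. Note that
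$\E[1/u]\le1+\log_4m$.

\begin{lemma}\label{lem:precision}
For independent $m$-precisions $u_1,\dots,u_m$ and fixed $a_1,\dots,a_m\ge0$,
\[
  \Pr[\exists j:\ a_j>u_j]\le\sum_ja_j
  \qquad\text{and}\qquad
  \Pr[\forall j:\ a_j\le u_j]\le\exp\Big(1-\frac14\sum_ja_j\Big).
\]
\end{lemma}

\subsection{Scanning All Shifts (and Non-Adaptive Time Complexity)}

\begin{lemma}\label{lem:scan}
There are an integer $H$ with $L\le H\le2^{O(\sqrt{\log n\log\log n})}$ and a
non-adaptive algorithm $\Scan(I,J,\tau)$ with the following guarantees. Given
intervals $I,J$ of length at most $n^3$ and a tolerance $\tau>0$, it outputs a
set $F\subseteq J$ as a union of intervals. With probability at least $1-n^{-10}$,
\[
  \{s\in J: d_I(s)\le\tau\}\ \subseteq\ F\ \subseteq\ \{s\in J:d_I(s)\le H\tau\}.
\]
Its expected running time is at most $H\cdot(1+(|I|+|J|)/\sqrt\tau)$.
\end{lemma}

The proof is in Appendix~\ref{app:scan}. Its idea is that, by
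Lemma~\ref{lem:precision}, two substrings can be compared by examining a $1/m$
fraction of their pairs of corresponding blocks with tolerance $\tau/m$, for
various $m$. To serve all shifts at once, we sample the blocks of each string at
rate $1/\sqrt m$. The saving offsets the factor $\sqrt m$ that the smaller
tolerance costs.

From now on $H$ is fixed. Note that $H\le B$ and $H^{2D}=B^{O(1)}$. The lemma
already closes, up to subpolynomial factors, the gap between non-adaptive time and
query complexity that was left open in~\cite{GKKS22}.

\begin{corollary}\label{cor:nonadaptive}
For $10Ht\le T\le n$, the $t$ vs $T$ gap problem has a non-adaptive algorithm with
running time $H^{O(1)}\cdot n\sqrt t/T$.
\end{corollary}

\begin{proof}
We use the following reduction from~\cite[Section~3]{GKKS22}. For
$t\le\phi\le T/10$, it solves the $t$ vs $T$ problem with error probability at most
$1/e$ by $O(n/T)$ non-adaptive calls to an oracle for the $t$ vs $\phi$ problem.
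The calls are on pairs $(x_I,y_I)$ of total length $O(\phi n\log n/T)$. The
reduction itself takes $O(n/T)$ time and reads no input. Take $\phi=Ht$, answer
the calls by $\Scan(I,\{0\},t)$, and take the majority of a constant number of
runs. Markov's inequality gives a worst-case time bound.
\end{proof}

\section{Sublinear Algorithm for Subpolynomial Gap}\label{sec:main}

We first explain which shift to test (Section~\ref{sec:central}) and how to record
a failed test (Section~\ref{sec:cert}). The algorithm follows in
Section~\ref{sec:alg}, and the remaining subsections analyze it.

\subsection{Choosing a Central Shift}\label{sec:central}

The next lemma adapts the standard argument on maximal dissociated sets from
additive combinatorics~\cite{TV06}.

\begin{lemma}\label{lem:central}
Let $S$ be a nonempty subset of an arithmetic progression with $m\le n$ terms. In
time $m^{O(1)}$ we can find $s\in S$, called \emph{central}, with the following
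property. For every $S'\subseteq S$ with $|S\setminus S'|<|S|/L$, the element $s$
is an alternating sum of at most $L$ elements of $S'$.
\end{lemma}

\begin{proof}
Alternating sums commute with affine maps, so assume $S\subseteq[0..m)$. Call
$Z\subseteq S$ \emph{free} if the pairs $(|A|,\sum_{a\in A}a)$, for $A\subseteq Z$,
are all distinct. Then $2^{|Z|}\le(m+1)(m^2+1)$, and so $|Z|\le L$.

Let $Z$ be a maximal free subset of some $U\subseteq S$, and let
$s\in U\setminus Z$. Two different subsets of $Z\cup\{s\}$ have equal size and
sum, and exactly one of them contains $s$. After cancelling their common elements,
we see that $s$ is an alternating sum of at most $L$ elements of $Z$. For $s\in Z$
this is trivially true as well.

Greedily remove maximal free subsets $Z_1,\dots,Z_q$ from $S$ until nothing
remains, and pick $s\in Z_q$. Then $q\ge|S|/L$, and $s$ is an alternating sum of
at most $L$ elements of each $Z_i$. A set $S'$ as in the statement contains one of
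the disjoint sets $Z_i$.
\end{proof}

\subsection{Certificates}\label{sec:cert}

A \emph{block} of \emph{height} $j\in[0..D]$ is an interval
$v=[iB^j..(i+1)B^j)\subseteq[0..N)$. If $j\ge1$, its \emph{children} are the $B$
blocks of height $j-1$ inside it.

Each use of Lemma~\ref{lem:basic}(e) increases the tolerance and needs a margin
around the block. We track both with a \emph{level} $r\in[0..2D]$. Let $v^{[r]}$
be $v$ extended by $(2D-r)|v|$ positions on each side. For a block $v$ of height
$j$ and a \emph{budget} $k>0$, define
\[
  Q=L^{2D},\qquad \Lambda=QL^5,\qquad \theta_r(v,k)=k\,H^{r-2D}\Lambda^{-j}.
\]
Thus $k/B^{O(1)}\le\theta_r\le k$ and $\theta_{r+1}=H\theta_r\ge L\theta_r$.

\begin{definition}
A \emph{certificate} $c$ consists of a block $v$, a budget $k$ and, unless $c$ is
a \emph{leaf}, $Q$ lists. Each list has at most $L^2$ \emph{members}, which are
certificates for children of $v$ with budgets at most $k$. We write
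$\theta_r(c)=\theta_r(v,k)$ and
\[
  A_r(c)=\{s\in\mathbb Z:\ d_{v^{[r]}}(s)\le\theta_r(c)\}.
\]
Given $R>0$, we call $c$ \emph{$R$-terminal} if it is a leaf or $|v|\le B^2R$. The
set $F_r^R(c)$ of \emph{accepted} shifts is defined recursively.
\begin{itemize}
\item If $c$ is $R$-terminal, then $F^R_r(c)=A_r(c)$.
\item Otherwise, a list \emph{rejects} $s$ if it has a member $c'$ with
$\dist(s,F_r^R(c'))>\theta_r(c)$. The set $F_r^R(c)$ consists of the shifts that
are rejected by at most $L^{r+1}$ lists.
\end{itemize}
\end{definition}

The set $A_r(c)$ contains the shifts that really are good, and $F_r^R(c)$ is a
cheaper substitute for it. The next notion ensures that the substitute loses no
good shift.

\begin{definition}\label{def:faithful}
Every leaf is \emph{faithful}. Any other certificate $c$ is faithful if all members
of its lists are faithful and, for every level $r$ and every $s\in A_r(c)$, at
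most $L$ lists have a member $c'$ with $\dist(s,A_r(c'))>\theta_r(c)$.
\end{definition}

\begin{lemma}\label{lem:mono}
If $c$ is faithful and $R\ge R'$, then
$A_r(c)\subseteq F_r^R(c)\subseteq F_r^{R'}(c)$.
\end{lemma}

\begin{proof}
The first inclusion holds for every $R$ by induction on the height, since
$L\le L^{r+1}$. If $c$ is $R$-terminal, the second inclusion is the first one for
$R'$. Otherwise $c$ is not $R'$-terminal either, and the second inclusion follows
by induction, because enlarging the sets of the members can only enlarge the set
of $c$.
\end{proof}

The following closure property is the reason for cutting certificates off at
length $B^2R$.

\begin{lemma}\label{lem:closure}
Let $c$ be a certificate with budget at most $R$, for a block $v$ of height $j$
with $|v|>BR$, and let $r<2D$. Let $m\le L$ be odd, and let
$s_1,\dots,s_m\in F_r^R(c)$ be pairwise within distance $2(D+1-j)R$. Then
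$s=s_1-s_2+\dots+s_m$ belongs to $F_{r+1}^R(c)$.
\end{lemma}

\begin{proof}
Suppose first that $c$ is $R$-terminal. Every sum
$(s_1-s_2)+\dots+(s_{2i-1}-s_{2i})$ has absolute value at most
$L(D+1)R\le BR<|v|$. So Lemma~\ref{lem:basic}(e) applies with $I=v^{[r+1]}$ and
$I^+=v^{[r]}$, and gives $d_{v^{[r+1]}}(s)\le L\theta_r(c)\le\theta_{r+1}(c)$.

Otherwise we use induction on $j$. At most $L\cdot L^{r+1}$ lists reject some
$s_i$ at level $r$. Let $c'$ be a member of any other list. For each $i$ choose
$s_i'\in F_r^R(c')$ with $|s'_i-s_i|\le\theta_r(c)\le R$. The $s_i'$ are pairwise
within distance $2(D+2-j)R$, and the block of $c'$ has length $|v|/B>BR$. By
induction their alternating sum lies in $F^R_{r+1}(c')$. It is within
$L\theta_r(c)\le\theta_{r+1}(c)$ of $s$. Hence at most $L^{r+2}$ lists reject $s$
at level $r+1$.
\end{proof}

\begin{lemma}\label{lem:eval}
Let $c$ have budget at most $R$, let $r<2D$, and let $J$ be an interval of length
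at most $5R$, where $R\le n$. Using at most $B$ calls to \Scan{}, we can compute a
set $\tilde F\subseteq J$ such that, if these calls are correct,
\[
  F_r^R(c)\cap J\ \subseteq\ \tilde F\ \subseteq\ F_{r+1}^R(c).
\]
Each call has the form $\Scan(w^{[r]},J',\theta_r(c'))$, where $c'$ is an
$R$-terminal certificate within $c$, its block is $w$, and $|J'|=O(DR)$. The total
time is at most $B^{O(1)}$ times the time spent in these calls.
\end{lemma}

\begin{proof}
Descend from $c$, stopping at $R$-terminal certificates. There are at most
$(QL^2)^D\le B$ of them. At depth $i$ we consider only the shifts within distance
$iR$ of $J$. For a terminal $c'$, the stated call returns a set that contains the
relevant part of $A_r(c')$. This set is contained in $A_{r+1}(c')$ by
Lemma~\ref{lem:basic}(b), as $H\theta_r=\theta_{r+1}$.

For a non-terminal certificate, apply the definition of $F_r^R$ to the sets
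computed for its members. Only elements within distance $\theta_r\le R$ of the
shifts under consideration matter. The two inclusions follow by induction, because
the definition is monotone in the members' sets, in the radius, and in the number
of rejecting lists allowed. All sets are unions of intervals. We only widen them,
intersect them and count how many contain a point, which is done by sorting
endpoints.
\end{proof}

\subsection{The Sublinear Algorithm}\label{sec:alg}

Set
\[
  \Gamma=4B,\qquad k_0=(4D+1)H^{2D}\Lambda^Dt,\qquad K_0=T/2,\qquad
  \kappa=\max\{1,\ k_0K_0/N\}.
\]
Since $k_0=tB^{O(1)}$, we can choose $c_0$ in Theorem~\ref{thm:main} so that
$\Gamma k_0\le K_0$. Note that $\kappa\le k_0$.

The main procedure is $\Search(v,s_0,R,k,K)$. It considers the set $J$ of shifts
within distance $R$ of $s_0$. It either \emph{succeeds}, claiming that
$d_v(s)\le K$ for some $s\in J$, or it \emph{fails} and returns a certificate with
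block $v$ and budget $k$. The algorithm calls $\Search([0..N),0,k_0,k_0,K_0)$, and
outputs \close{} if this call succeeds and \far{} otherwise. The procedure has two
modes.

\paragraph{The Direct Mode}
This mode is used if $|v|\le B^2R$ or $K\le\Gamma\kappa$. Call $\Scan(v,J,k)$. If
the result is nonempty, succeed. Otherwise fail, and return the leaf with block
$v$ and budget $k$.

\paragraph{The Elimination Mode}
This mode is used in all other cases. Let $j$ be the height of $v$, let
$r=2(D-j)$, and abbreviate $\theta_i=\theta_i(v,k)$. Perform $Q$ \emph{passes}.
Each pass starts with an empty list and the candidate set
$S=J\cap(\min J+\lceil\theta_0\rceil\mathbb Z)$. It repeats the following
\emph{round} until $S$ is empty.
\begin{enumerate}
\item Find a central $s\in S$ by Lemma~\ref{lem:central}, and call
$\Test(v,s,k,K)$. If it accepts, \Search{} succeeds at once.
\item Otherwise \Test{} returns a certificate $c'$ for a child of $v$. Append $c'$
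to the list.
\item Apply Lemma~\ref{lem:eval} to $c'$, with parameters $R$ and $r$, on the
shifts within distance $2R$ of $s_0$. Let $\tilde F$ be the result.
\item Delete from $S$ every $s'$ with $\dist(s',\tilde F)>\theta_{r+1}$.
\end{enumerate}
If all passes end with $S$ empty, fail, and return the certificate with block $v$,
budget $k$ and the $Q$ lists.

\paragraph{Testing One Shift}
The procedure $\Test(v,s,k,K)$ draws an independent $B$-precision $u_w$ for every
child $w$ of $v$, and sets
\[
  K_w=Ku_w/L,\qquad \bar k_w=\min\{k,\ K_w/\Gamma\},\qquad f_w=0 .
\]
It skips the children with $|w|\le K_w$ and handles the others one at a time. For
a child $w$ and $i=0,1,2,\dots$, it calls $\Search(w,s,k,k_w,K_w)$ with
\[
  k_w=\min\big\{\bar k_w,\ 2^i\max\{k/B,\kappa\}\big\},
\]
moving to the next child as soon as a call succeeds. After each failed call it
sets $f_w=k_w$, stores the returned certificate as $c_w$, and applies the first of
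the following rules that is relevant, if any.
\begin{enumerate}
\item[(i)] \textbf{Cap.} If $k_w=\bar k_w$, stop and return $c_w$.
\item[(ii)] \textbf{Overflow.} If $\sum_{w'}f_{w'}\ge k$, choose a child $w'$ with
probability proportional to $f_{w'}$, stop, and return $c_{w'}$.
\end{enumerate}
If it gets through all the children without stopping, it accepts.

\paragraph{Stopping Condition}
If a pass needs more than $L^2$ rounds, the whole algorithm halts with output
\far{}. It does the same if it runs for ten times the bound of
Lemma~\ref{lem:time} below. We disregard this second rule until the lemma is
proved.

\subsection{Analysis}\label{sec:analysis}

\begin{claim}\label{claim:inv}
Every call to \Search{} satisfies
\[
  \min\{\kappa,K/\Gamma\}\le k\le K/\Gamma,\qquad k\le R\le BLk,\qquad
  k\ge\kappa/(BL).
\]
In the elimination mode, $k\ge\kappa$ and $j\ge1$. The parameters $R$ and $k$ do
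not increase from a call to its subcalls.
\end{claim}

\begin{proof}
The first call satisfies the displayed bounds. Suppose that a call satisfies them
and uses the elimination mode. Then $K>\Gamma\kappa$, so $k\ge\kappa\ge1$. Also
$|v|>B^2R\ge1$, so $j\ge1$. A subcall has range $k$ and a budget $k_w$ with
$\min\{\kappa,K_w/\Gamma\}\le k_w\le\min\{k,K_w/\Gamma\}$. Moreover,
$K\ge\Gamma k$ gives
\begin{equation}\label{eq:cap}
  \bar k_w\ge ku_w/L\ge k/(BL).
\end{equation}
Hence $k_w\ge k/(BL)\ge\kappa/(BL)$, which gives the remaining bounds.
\end{proof}

It follows that an initial candidate set has at most
$2R/\theta_0+1=B^{O(1)}\le n$ elements, so Lemma~\ref{lem:central} applies. A call
to \Search{} makes at most $QL^2$ calls to \Test{}. Each of these tries at most
$1+\log B\le L$ budgets per child. So there are at most $2(QL^3B)^D\le n^2$ calls
to \Search{} in total, and at most $n^3$ calls to \Test{} and \Scan{}. The
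probability bounds below hold conditionally on the history before the call in
question, so we may take union bounds over calls. In particular, all calls to
\Scan{} are correct with probability $1-o(1)$.

Theorem~\ref{thm:main} will follow from three lemmas.

\begin{lemma}\label{lem:close}
If $\ed(x,y)\le t$, the algorithm outputs \close{} with probability $1-o(1)$.
\end{lemma}

\begin{lemma}\label{lem:far}
If $\ed(x,y)>T$, the algorithm outputs \far{} with probability $1-o(1)$.
\end{lemma}

\begin{lemma}\label{lem:time}
On every input, the expected running time is at most
$B^{O(1)}(n/T+\sqrt{nt/T})$.
\end{lemma}

By Markov's inequality, the time limit in the stopping condition adds at most
$1/10$ to the error probability.

\subsection{Proof of Close Case $\ed(x,y)\le t$}

We show that certificates accept all good shifts, and that a failed call returns a
certificate that accepts no shift in its range.

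\begin{claim}\label{claim:faithful}
With probability $1-o(1)$, all certificates returned by \Search{} are faithful.
\end{claim}

\begin{proof}
Consider a call in the elimination mode, with block $v$ of height $j$ and budget
$k$, and write $\theta_r=\theta_r(v,k)$. Fix a level $r$ and any shift $s^*$ with
$d_{v^{[r]}}(s^*)\le\theta_r$. The intervals $w^{[r]}$, for the children $w$ of
$v$, lie in $v^{[r]}$ and cover each point at most $4D+1$ times. By
Lemma~\ref{lem:basic}(d) there are shifts $s_w$ with
\[
  |s_w-s^*|\le\theta_r,\qquad \sum_wd_{w^{[r]}}(s_w)\le(8D+2)\theta_r .
\]
They do not depend on the random choices of the call. Put
$z_w=d_{w^{[r]}}(s_w)/(\Lambda\theta_r)$, so that $\sum_wz_w\le(8D+2)/\Lambda$.

A certificate $c'$ with block $w$ and budget $k'$ has
$\theta_r(c')=\Lambda\theta_rk'/k$. Call it \emph{harmful} if $z_w>k'/k$. If it is
not harmful, then $s_w\in A_r(c')$, and so $\dist(s^*,A_r(c'))\le\theta_r$.

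We bound the probability that one call to \Test{} returns a harmful certificate.
Under the cap rule, $k'=\bar k_w\ge ku_w/L$ by~\eqref{eq:cap}. Harm then requires
$Lz_w>u_w$ for some $w$, which has probability at most $L\sum_wz_w$ by
Lemma~\ref{lem:precision}. Under the overflow rule, $c_w$ is chosen with
probability at most $f_w/k$, and it is harmful only if $f_w/k<z_w$. This
contributes at most $\sum_wz_w$. The total is at most
\[
  \frac{(L+1)(8D+2)}{\Lambda}\le\frac1{QL^2}.
\]
This bound holds whatever shift is tested and whatever happened earlier. So the
probability that $L$ or more of the at most $QL^2$ calls return harmful
certificates is at most $\binom{QL^2}{L}(QL^2)^{-L}\le1/L!$.

The condition in Definition~\ref{def:faithful} depends only on $s^*\bmod N$. A
union bound over $N$ residues, $2D+1$ levels and $n^2$ calls finishes the proof.
\end{proof}

\begin{claim}\label{claim:refute}
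Suppose that all calls to \Scan{} are correct and all returned certificates are
faithful. Then no pass needs more than $L^2$ rounds. If $\Search(v,s_0,R,k,K)$
fails and returns $c$, where $v$ has height $j$, then
$F^R_{2(D-j)}(c)\cap J=\emptyset$.
\end{claim}

\begin{proof}
We use induction on $j$, and write $r=2(D-j)$ and $\theta_i=\theta_i(v,k)$. If the
call fails in the direct mode, then every $s\in J$ has
$d_{v^{[r]}}(s)\ge d_v(s)>k\ge\theta_r$, as required. Now consider the elimination
mode, where $r\le2D-2$.

\emph{Each round that reaches step 4 deletes at least $|S|/L$ candidates.} Let $s$
be the central candidate and $c'$ the certificate returned by \Test{}. It came
from a failed call of height $j-1$ with center $s$ and range $k$. By induction,
$\dist(s,F^k_{r+2}(c'))>k$. Since $R\ge k$, Lemma~\ref{lem:mono} gives
\begin{equation}\label{eq:refuted}
  \dist(s,F^R_{r+2}(c'))>k .
\end{equation}
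Suppose that fewer than $|S|/L$ candidates are deleted. Then $s$ is an alternating
sum of at most $L$ survivors $s_i$. Each $s_i$ is within $\theta_{r+1}$ of some
$s_i'\in\tilde F\subseteq F^R_{r+1}(c')$. The $s_i'$ are pairwise within distance
$4R\le2(D+2-j)R$, and the block of $c'$ is longer than $BR$. By
Lemma~\ref{lem:closure}, their alternating sum lies in $F^R_{r+2}(c')$. It is
within $L\theta_{r+1}\le\theta_{r+2}\le k$ of $s$, contradicting~\eqref{eq:refuted}.
As $|S|\le n$, a pass therefore has at most $L\ln n+1\le L^2$ rounds.

\emph{If the call fails, every list rejects every $s\in J$ at level $r$.} Let $s'$
be an initial candidate with $|s'-s|\le\theta_0$. In each pass, $s'$ was deleted
because of some member $c'$ of the list, whose set $\tilde F$ satisfies
\[
  \dist(s,\tilde F)>\theta_{r+1}-\theta_0\ge\theta_r .
\]
An element of $F_r^R(c')$ within $\theta_r$ of $s$ would be within $2R$ of $s_0$,
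and would thus belong to $\tilde F$. So there is no such element, and the list
rejects $s$. Finally, $c$ is not $R$-terminal and $Q>L^{r+1}$, so
$s\notin F_r^R(c)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:close}]
The assumptions of Claim~\ref{claim:refute} hold with probability $1-o(1)$. Under
them, the limit on rounds is never exceeded. Suppose that the first call, on
$v=[0..N)$, fails and returns $c$. Claim~\ref{claim:refute} and
Lemma~\ref{lem:mono} give $0\notin A_0(c)$. But periodicity and
Lemma~\ref{lem:basic}(c) give $d_{v^{[0]}}(0)\le(4D+1)t=\theta_0(c)$, a
contradiction.
\end{proof}

\subsection{Proof of Far Case $\ed(x,y)>T$}

\begin{proof}[Proof of Lemma~\ref{lem:far}]
Consider a call $\Test(v,s,k,K)$ with $d_v(s)>K$. For each child $w$, let
$a_w=\min_{|s'-s|\le k}d_w(s')$. By Lemma~\ref{lem:basic}(a) and~(c),
\[
  \sum_wa_w\ge d_v(s)-2Bk>K/2 .
\]
By Lemma~\ref{lem:precision}, applied to the numbers $La_w/K$, the probability
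that $a_w\le K_w$ for all $w$ is at most $e^{1-L/8}$. So with probability
$1-o(1)$ this happens in no such call, and all calls to \Scan{} are correct.

Under this event we show, by induction on the height, that a successful call to
\Search{} has some $s\in J$ with $d_v(s)\le K$. In the direct mode, \Scan{} finds
a shift with $d_v(s)\le Hk\le\Gamma k\le K$. In the elimination mode,
$\Test(v,s,k,K)$ accepted for some $s\in J$. Every skipped child has
$a_w\le|w|\le K_w$, and every other child has $a_w\le K_w$ by induction. Hence
$d_v(s)\le K$.

If the first call succeeds, Lemma~\ref{lem:basic}(a) now gives
$\ed(x,y)\le K_0+2k_0\le T$.
\end{proof}

\subsection{Query and Time Complexity Analysis}

The running time bounds the number of queries. Define the \emph{size} of a call
$\Search(v,s_0,R,k,K)$ as
\[
  \Phi=k+\kappa|v|/K .
\]

\begin{claim}\label{claim:local}
Excluding its recursive calls, a call of size $\Phi$ takes expected time
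$B^{O(1)}\Phi/\sqrt\kappa$.
\end{claim}

\begin{proof}
By Claim~\ref{claim:inv}, $\Phi/\sqrt\kappa\ge1/(BL)$. So we may ignore work that
costs $B^{O(1)}$, such as finding central candidates and drawing precisions. It
remains to consider at most $QL^2B$ calls to \Scan{}. Each has tolerance at least
$\kappa/B^{O(1)}$ and involves $O(DR)+1\le B^{O(1)}\Phi$ shifts. By
Lemmas~\ref{lem:scan} and~\ref{lem:eval}, it suffices to show that each scanned
interval has length $B^{O(1)}\Phi$.

Such an interval has length at most $(4D+1)|w|$ for the relevant block $w$. If
$|w|\le B^2R$, we are done. Otherwise $w$ was handled in the direct mode, by the
current call or by a call below it, with some parameters $R'\le R$ and $K'$. Since
$|w|>B^2R'$, we must have $K'\le\Gamma\kappa$. The ratio $|v|/K$ is multiplied by
$L/(Bu_w)\le L$ in each recursive step. Hence
\[
  |w|\le\Gamma\kappa\,|w|/K'\le\Gamma L^D\kappa|v|/K\le B^{O(1)}\Phi .\qedhere
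\]
\end{proof}

\begin{claim}\label{claim:sizes}
For a call of size $\Phi$, the calls to \Search{} made directly by one of its
calls to \Test{} have expected total size $O(L^3\Phi)$.
\end{claim}

\begin{proof}
Let $w$ be a child that is not skipped. If only one budget is tried for $w$, it is
at most $k/B+\kappa\le k/B+\kappa|w|/K_w$. If several are tried, then all but the
last failed, and these form a doubling sequence. So all of them sum to at most
$4f_w$, where $f_w$ is the final value. By the overflow rule, $\sum_wf_w\le2k$.
Each child receives at most $L$ calls, so the total size is at most
\[
  9k+(L+1)\kappa\sum_w|w|/K_w .
\]
Finally, $\E\sum_w|w|/K_w=(L|v|/K)\cdot\E[1/u_w]\le L^2|v|/K$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:time}]
Let $\Phi_0=k_0+\kappa N/K_0$ be the size of the first call. By
Claim~\ref{claim:sizes}, the expected total size grows by a factor $O(QL^5)$ from
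one depth of the recursion to the next. The expected total size of all calls is
thus $L^{O(D^2)}\Phi_0\le B\Phi_0$. By Claim~\ref{claim:local}, the expected time
is $B^{O(1)}\Phi_0/\sqrt\kappa$.

If $\kappa=1$, then $k_0\le N/K_0$ and $\Phi_0/\sqrt\kappa\le2N/K_0$. Otherwise
$\Phi_0/\sqrt\kappa=2\sqrt{Nk_0/K_0}$. Substituting $N\le Bn$, $k_0=tB^{O(1)}$ and
$K_0=T/2$ proves the lemma, and with it Theorem~\ref{thm:main}.
\end{proof}

\subsection{Estimating the Distance}

\begin{corollary}\label{cor:estimate}
With probability at least $2/3$, one can estimate $\ed(x,y)$ within a factor
$\Psi^{O(1)}$ in time $(n/(1+\ed(x,y))+\sqrt n)\cdot\Psi^{O(1)}$.
\end{corollary}

\begin{proof}
Let $g=\lceil\Psi^{c_0}\rceil$. Go through the powers of two $t\le n/g$ in
decreasing order, and solve each $t$ vs $gt$ problem by the majority of
$O(\log n)$ runs. Output the first $t$ with answer \far{}. If all answers are
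correct, then $t<\ed(x,y)\le2gt$, which also gives the time bound. If no answer is
\far{}, then $\ed(x,y)\le g$, and we compute it exactly in time
$O(n+g^2)$~\cite{LMS98}.
\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}

Jin and Kociumaka~\cite{JK25} prove a bound of the same form for their Hamming
distance problem. We give a direct proof for edit distance, using randomly shifted
strings as in~\cite{BEK03}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\rho=40T/n\le1/2$, and let the bits of $x$ be independent, each equal to $1$
with probability $\rho$. Under $\mathcal D_{\mathrm{far}}$, the string $y$ is an
independent copy of $x$. Under $\mathcal D_{\mathrm{close}}$, it is the cyclic
shift of $x$ by a uniform $s\in[0..m)$, where $m=\lfloor t/2\rfloor+1$. In the
latter case $\ed(x,y)\le2s\le t$.

Under $\mathcal D_{\mathrm{far}}$, the string $x$ has at least $20T$ ones except
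with probability $e^{-5}$, and each such string has probability at most
$\rho^{20T}$. An alignment of cost at most $T$ is a sequence of at most $2n$ steps,
at most $T$ of which are edits, of four possible kinds. So at most
$(8en/T)^T=(320e/\rho)^T$ strings are within distance $T$ of $y$. Therefore
\[
  \Pr[\ed(x,y)\le T]\le e^{-5}+(320e\cdot2^{-19})^T<0.01 .
\]
It follows that a correct algorithm with $q$ queries yields a deterministic one
whose transcripts under the two distributions have total variation distance at
least $0.3$. We may assume that it never repeats a query.

A transcript $\pi$ \emph{excludes} $s$ if it contains $x_i$ and $y_{i+s}$, with
different values, for some $i$ (indices modulo $n$). If $\pi$ does not exclude
$s$, then its probability given the shift $s$ is at least
$\Pr_{\mathrm{far}}[\pi]$, since each pair of identified positions contributes one
factor instead of two. If $\pi$ excludes $X(\pi)$ of the $m$ shifts, we get
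$\Pr_{\mathrm{close}}[\pi]\ge(1-X(\pi)/m)\Pr_{\mathrm{far}}[\pi]$. So the total
variation distance is at most $\E_{\mathrm{far}}[X]/m$.

Every exclusion involves a revealed $1$, and each revealed $1$ is involved in
excluding at most $\min\{m,q\}$ shifts. Under $\mathcal D_{\mathrm{far}}$, the
expected number of revealed ones is at most $\rho q$. Thus
$\rho q\min\{1,q/m\}\ge0.3$, which gives both $q=\Omega(n/T)$ and
$q=\Omega(\sqrt{nt/T})$.
\end{proof}

\begin{thebibliography}{GKKS22}\small
\bibitem[AKO10]{AKO10} A. Andoni, R. Krauthgamer and K. Onak. Polylogarithmic
approximation for edit distance and the asymmetric query complexity. FOCS 2010.
\bibitem[AN10]{AN10} A. Andoni and H. L. Nguyen. Near-optimal sublinear time
algorithms for Ulam distance. SODA 2010.
\bibitem[AN20]{AN20} A. Andoni and N. S. Nosatzki. Edit distance in near-linear
time: it's a constant factor. FOCS 2020.
\bibitem[AO12]{AO12} A. Andoni and K. Onak. Approximating edit distance in
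near-linear time. SIAM J. Comput., 2012.
\bibitem[AP90]{AP90} B. Awerbuch and D. Peleg. Sparse partitions. FOCS 1990.
\bibitem[BCFK24]{BCFK24} K. Bringmann, A. Cassis, N. Fischer and T. Kociumaka.
Faster sublinear-time edit distance. SODA 2024. arXiv:2312.01759.
\bibitem[BCFN22]{BCFN22} K. Bringmann, A. Cassis, N. Fischer and V. Nakos.
Almost-optimal sublinear-time edit distance in the low distance regime. STOC 2022.
\bibitem[BCR20]{BCR20} J. Brakensiek, M. Charikar and A. Rubinstein. A simple
sublinear algorithm for gap edit distance. arXiv:2007.14368.
\bibitem[BEK$^+$03]{BEK03} T. Batu, F. Erg\"un, J. Kilian, A. Magen,
S. Raskhodnikova, R. Rubinfeld and R. Sami. A sublinear algorithm for weakly
approximating edit distance. STOC 2003.
\bibitem[BI15]{BI15} A. Backurs and P. Indyk. Edit distance cannot be computed in
strongly subquadratic time (unless SETH is false). STOC 2015.
\bibitem[CGK16]{CGK16} D. Chakraborty, E. Goldenberg and M. Kouck\'y. Streaming
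algorithms for computing edit distance without exploiting suffix trees. Preprint,
2016.
\bibitem[GKKS22]{GKKS22} E. Goldenberg, T. Kociumaka, R. Krauthgamer and B. Saha.
Gap edit distance via non-adaptive queries: simple and optimal. FOCS 2022.
arXiv:2111.12706.
\bibitem[GKS19]{GKS19} E. Goldenberg, R. Krauthgamer and B. Saha. Sublinear
algorithms for gap edit distance. FOCS 2019. arXiv:1910.00901.
\bibitem[Ind01]{Ind01} P. Indyk. On approximate nearest neighbors under
$\ell_\infty$ norm. J. Comput. Syst. Sci., 2001.
\bibitem[IW05]{IW05} P. Indyk and D. Woodruff. Optimal approximations of the
frequency moments of data streams. STOC 2005.
\bibitem[JK25]{JK25} C. Jin and T. Kociumaka. Near-optimal property testers for
pattern matching. arXiv:2510.17645.
\bibitem[KS20]{KS20} T. Kociumaka and B. Saha. Sublinear-time algorithms for
computing \& embedding gap edit distance. FOCS 2020.
\bibitem[Lev65]{Lev65} V. I. Levenshtein. Binary codes capable of correcting
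deletions, insertions and reversals. Doklady Akad. Nauk SSSR, 1965.
\bibitem[LMS98]{LMS98} G. M. Landau, E. W. Myers and J. P. Schmidt. Incremental
string comparison. SIAM J. Comput., 1998.
\bibitem[OAI26]{OAI26} OpenAI. An almost-linear approximation scheme for edit
distance. Preprint, September 2026.
\bibitem[TV06]{TV06} T. Tao and V. Vu. \emph{Additive Combinatorics}. Cambridge
University Press, 2006.
\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:scan}}\label{app:scan}

Let $h=L^2$, and let $b$ be a power of $4$ with
$\log b=\Theta(\sqrt{\log n\log\log n})$. The \emph{size} of a family of sets is
the sum of their cardinalities.

\subsection{Intersecting Graphs}

We will need to find the pairs that are adjacent in each of $b$ graphs, without
listing all pairs. An approximate answer suffices. We obtain it by region
growing~\cite{AP90}, with a potential similar to the one in Indyk's data structure
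for $\ell_\infty$~\cite{Ind01}.

\begin{lemma}\label{lem:intersect}
Let $G_0,\dots,G_{b-1}$ be graphs on a set $P$, each given as a union of cliques.
Suppose that $|P|$ and the total size of all the cliques are at most $W\le n^5$.
In time $\tilde O(bW)$ we can compute a family of size at most $6|P|$ that covers
$P$ and has the following properties.
\begin{enumerate}
\item[(a)] Two vertices that are adjacent in every $G_j$ lie in a common set.
\item[(b)] Two vertices in a common set are at distance at most $h$ in every $G_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give each vertex a weight equal to $\lceil W/|P|\rceil$ plus the number of cliques
containing it. Write $\omega(U)$ for the weight of a set $U$, so that
$\omega(P)\le3W$. Let $\epsilon=1/\lceil\log 3W\rceil$. Start with the family
$\{P\}$. For each $j$ in turn, replace every set $U$ of the family as follows.

Set $U'=U$. While $U'$ is nonempty, pick a vertex of $U'$, and let $N_i$ be the
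ball of radius $i$ around it in the graph induced by $G_j$ on $U'$. Take the first
$i\ge0$ with
\[
  \omega(N_{i+1})^{1+\epsilon}\le\omega(N_i)\,\omega(U)^\epsilon .
\]
Add $N_{i+1}$ to the new family, and remove $N_i$ from $U'$.

When the first endpoint of an edge inside $U$ is removed, both endpoints are in
$N_{i+1}$. This proves (a). For (b), let $\xi_i=\ln(\omega(U)/\omega(N_i))$. As
long as we do not stop, $\xi_{i+1}<\xi_i/(1+\epsilon)$. We have $\xi_0\le\ln3W$,
every positive $\xi_i$ is at least $1/(3W)$, and we stop if $\xi_i=0$. So
$i=O(\log^2W)$, and $N_{i+1}$ has diameter at most $h$ in $G_j$. Later steps only
pass to subsets.

The removed balls partition $U$, so the sum of $\omega(\cdot)^{1+\epsilon}$ over
the family never increases. The total weight of the family is therefore always at
most $(3W)^{1+\epsilon}\le6W$, and its size is at most $6|P|$.

Restricting the cliques to $U$ takes time $\tilde O(\omega(U))$. Growing a ball
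takes time $\tilde O(\omega(N_{i+1}))$, because we scan only cliques that meet
$N_i$, once each, and their remaining vertices all lie in $N_{i+1}$. So each $j$
takes time $\tilde O(W)$.
\end{proof}

\subsection{Clustering Windows}

A \emph{position} is an index into one of the two strings, together with the name
of that string. The \emph{$\ell$-window} at $p$ is the substring of length $\ell$
that starts at $p$. The \emph{$\ell$-cell} of index $a$ in either string is the
set of positions $[a\ell..(a+1)\ell)$. The \emph{$\tau$-grid} consists of the
positions divisible by $\lceil\tau/8\rceil$. Rounding a position down to this grid
moves it by less than $\tau/8$. So rounding two positions changes the distance
between their windows by less than $\tau/2$.

The procedure $\Cover(\mathcal A,\ell,\tau)$ takes a set $\mathcal A$ of
$\ell$-cells, where $\ell\ge\tau$. Let $P$ be the set of $\tau$-grid positions in
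these cells. It outputs a family of subsets of $P$, called \emph{clusters}, of
size at most $6Lb^2|P|$. For $\ell<b^{i+1}$ and $g_i=21bh(8hL+1)^i$, we aim at two
properties.
\begin{enumerate}
\item[(C1)] Positions whose $\ell$-windows are at distance at most $\tau$ share a
cluster.
\item[(C2)] Positions that share a cluster have $\ell$-windows at distance at most
$g_i\tau$.
\end{enumerate}

\paragraph{Base cases}
If $\tau<1$, read the cells and their right neighbors, and group equal windows by
suffix sorting, in time $\tilde O(|\mathcal A|\ell)$. Otherwise, if
$\ell\le20bh\tau$, output the single cluster $P$. Both properties hold in either
case.

\paragraph{Recursive case}
Let $\ell'=\lfloor\ell/b\rfloor$, so that $\ell'\ge19h\tau$. For $p\in P$ and
$0\le j<b$, put $p_j=p+j\ell'$. The \emph{type} of $p$ is
$\lfloor p/\ell'\rfloor\bmod b$. If $p$ has type $\alpha$, the $\ell'$-cell
containing $p_j$ has index $\alpha+j$ modulo $b$. Call all these $\ell'$-cells
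\emph{relevant}. There are $O(b|\mathcal A|)$ of them. We perform $L$ independent
repetitions of the following steps, and output all the clusters found.
\begin{enumerate}
\item For each residue $a$ modulo $b$, draw independent integers
$e_a,e'_a\in[0..\log_4b]$, each of which is at least $e$ with probability $2^{-e}$.
\item For each $e\in[0..\log_4b]$, let $\mathcal A_e$ consist of the relevant cells
whose index $a$ satisfies $\max\{e_a,e'_a\}\ge e$, together with their left and
right neighbors. Compute $\mathcal C_e=\Cover(\mathcal A_e,\ell',\tau_e)$, where
$\tau_e=8\tau\cdot4^{-e}\le\ell'$.
\item For each ordered pair of types $(\alpha,\alpha')$, let
$e(j)=\min\{e_{\alpha+j},e'_{\alpha'+j}\}$. Define graphs $G_0,\dots,G_{b-1}$ on
the positions in $P$ of type $\alpha$ or $\alpha'$. Each cluster
$Z\in\mathcal C_{e(j)}$ gives $G_j$ a clique, consisting of those $p$ for which
$p_j$ is within $2\tau$ of a position of $Z$ in the same string. Apply
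Lemma~\ref{lem:intersect} to these graphs, and take the resulting sets as clusters.
\end{enumerate}
For fixed $(\alpha,\alpha')$, the numbers $u_j=4^{-e(j)}$ are independent
$b$-precisions, and $\tau_{e(j)}=8\tau u_j$. If $p$ has type $\alpha$ or
$\alpha'$, then all positions within $2\tau$ of $p_j$ lie in cells of
$\mathcal A_{e(j)}$.

We now verify (C1) and (C2), assuming that they hold for the recursive calls.

\paragraph{Close windows}
Let the windows at $p,p'\in P$ be at distance at most $\tau$, and consider the
pair formed by their types. Lemma~\ref{lem:basic}(d) gives offsets
$|\delta_j|\le\tau$ such that the distances $a_j$ between the $\ell'$-windows at
$p_j$ and $p'_j+\delta_j$ sum to at most $2\tau$. By Lemma~\ref{lem:precision},
with probability at least $1/2$ we have $a_j\le4\tau u_j=\tau_{e(j)}/2$ for all
$j$.

In that event, round $p_j$ and $p'_j+\delta_j$ to the $\tau_{e(j)}$-grid. The
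resulting positions are within $2\tau$ of $p_j$ and $p'_j$, respectively, and
their windows are at distance at most $\tau_{e(j)}$. So they share a cluster of
$\mathcal C_{e(j)}$. Thus $p$ and $p'$ are adjacent in every $G_j$, and they share
an output cluster. All $L$ repetitions miss this event with probability at most
$2^{-L}$.

\paragraph{Far windows}
Let the windows at $p,p'\in P$ be at distance more than $g_i\tau$. Put
$\lambda=\lceil4h\tau\rceil\le5h\tau$, and let the \emph{core} at a position be its
$\ell'$-window with $\lambda$ symbols removed from each end. Let $a_j$ be the
least distance between the cores at $p_j$ and $p'_j+\delta$, over
$|\delta|\le\lambda$. These numbers do not depend on the random choices of this
call. By Lemma~\ref{lem:basic}(a) and~(c), the two $\ell$-windows are at distance
at most $b+\sum_j(a_j+4\lambda)\le\sum_ja_j+21bh\tau$. Hence
\begin{equation}\label{eq:farsum}
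  \sum_ja_j>8hLg_{i-1}\tau .
\end{equation}

Suppose that $p$ and $p'$ share a cluster in some execution of step 3. For each
$j$, they are joined in $G_j$ by a path of at most $h$ edges. An edge $(q,q')$ of
this path gives offsets $|\beta|,|\beta'|\le2\tau$ such that the $\ell'$-windows at
$q_j+\beta$ and $q'_j+\beta'$ are at distance at most $g_{i-1}\tau_{e(j)}$. If
$|\delta-\beta|\le\lambda$, the core at $q_j+\delta$ lies inside the first of these
windows. By Lemma~\ref{lem:basic}(b), it is then within distance
$g_{i-1}\tau_{e(j)}$ of the core at $q'_j+\delta-\beta+\beta'$.

Follow the path starting from $\delta=0$. Each edge changes $\delta$ by at most
$4\tau$, so the condition $|\delta-\beta|\le\lambda$ holds at every edge, and
$|\delta|\le\lambda$ at the end. The triangle inequality gives
$a_j\le8hg_{i-1}\tau u_j$ for every $j$. By~\eqref{eq:farsum} and
Lemma~\ref{lem:precision}, this has probability at most $e^{1-L/4}$.

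\paragraph{Running time}
Define the \emph{volume} of a call as $V=|\mathcal A|\ell/\sqrt\tau$. Since
$\ell\ge\tau$, we have $|P|\le9V$. A position in $\mathcal C_{e(j)}$ is within
$2\tau$ of $p_j$ for $O(1)$ positions $p\in P$. So the cliques of $G_j$ have size
$O(1)$ times the size of $\mathcal C_{e(j)}$. The work done in a call is therefore
at most $(bL)^{O(1)}$ times the sum of its own volume and those of its immediate
subcalls.

We have $\E|\mathcal A_e|=O(2^{-e}b|\mathcal A|)$, so each subcall has expected
volume
\[
  O(2^{-e}b|\mathcal A|)\cdot\frac{\ell/b}{2^{-e}\sqrt{8\tau}}=O(V).
\]
There are at most $L^2$ immediate subcalls. For $\ell\le n^3$, the recursion has
depth $O(\log_bn)$. The expected total time is thus
\[
  b^{O(1)}L^{O(\log_bn)}\,V=2^{O(\sqrt{\log n\log\log n})}\,V ,
\]
and likewise $g_i=2^{O(\sqrt{\log n\log\log n})}$ for the relevant $i$. Symbols are
read only in the case $\tau<1$, in cells determined by the random choices alone,
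so the queries are non-adaptive.

\subsection{From Clusters to Shifts}

Let $\ell=|I|$. If $\ell<2\tau$, then $\Scan(I,J,\tau)$ returns $J$. Otherwise it
rounds to the $2\tau$-grid the position $\min I$ in $x$ and the positions
$\min I+s$, for $s\in J$, in $y$. The rounded positions lie in $O(1+|J|/\ell)$
cells, on which it runs \Cover{} with tolerance $2\tau$. This call has volume
$O((|I|+|J|)/\sqrt\tau)$. The output $F$ consists of those $s\in J$ whose rounded
position shares a cluster with the rounded position in $x$. It is a union of
intervals, at most one for each grid position.

Rounding changes distances by less than $\tau$. So (C1) shows that
$d_I(s)\le\tau$ implies $s\in F$, and (C2) shows that $s\in F$ implies
$d_I(s)\le(2g_i+1)\tau$.

The recursion has at most $n$ calls, each involving at most $n^4$ positions. A
union bound over calls, repetitions, pairs of types and pairs of positions bounds
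the error probability by $n^{-10}$, if $C$ is large enough. Choosing
$H=2^{O(\sqrt{\log n\log\log n})}$ larger than $L$, $2g_i+1$ and the overhead in
the running time proves Lemma~\ref{lem:scan}.\qed

\section{Missing Proofs from Section~\ref{sec:prelim}}\label{app:missing}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
Part (a) holds because moving a substring by one position costs at most two edits.
Part (b) is the standard fact that deleting the first symbols of two strings, or
their last symbols, does not increase their edit distance. Part (c) follows by
concatenating alignments.

For (d), fix an optimal alignment of $x_I$ with $y_{I+s}$. Charge each deletion or
substitution to its position in $I$, and each insertion to the next position of
$I$, if there is one. Let $a_i$ edits be charged to $I_i$, so that
$\sum_ia_i\le\mu\,d_I(s)$. These edits turn $x_{I_i}$ into a substring of $y$ that
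starts at $\min I_i+s_i$, for some $s_i$ with $|s_i-s|\le d_I(s)$. Its length
differs from $|I_i|$ by at most $a_i$. Hence $d_{I_i}(s_i)\le2a_i$.

For (e), let $\sigma_i=(s_1-s_2)+\dots+(s_{2i-1}-s_{2i})$. Since
$\sigma_{i-1}+s_{2i-1}=\sigma_i+s_{2i}$, the triangle inequality and (b) give
\[
  \ed(x_{I+\sigma_{i-1}},x_{I+\sigma_i})
  \le d_{I+\sigma_{i-1}}(s_{2i-1})+d_{I+\sigma_i}(s_{2i})
  \le d_{I^+}(s_{2i-1})+d_{I^+}(s_{2i}).
\]
Sum these bounds over $1\le i\le(m-1)/2$, and add
$d_{I+\sigma_{(m-1)/2}}(s_m)\le d_{I^+}(s_m)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:precision}]
We have $\Pr[u_j<a]\le a$ for every $a\ge0$, which gives the first bound. The
second is trivial if some $a_j>1$. For $1/m<a\le1$, the largest possible value of
$u_j$ below $a$ is at least $a/4$, so $\Pr[u_j<a]\ge a/4$. Thus
$\Pr[u_j<a]\ge a/4-1/m$ for all $a\in[0,1]$. By independence,
$\Pr[\forall j:a_j\le u_j]\le\prod_j\exp(1/m-a_j/4)$.
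\end{proof}

\end{document}
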